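\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}
\newcommand{\ve}{\varepsilon}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Occupation times of asymmetric long-range exclusion]{Scaling limits of occupation times in asymmetric long-range exclusion}
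\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the asymmetric exclusion process on $\ZZ$ with jump rates of order $|\cdot|^{-1-\alpha}$, in equilibrium at density $1/2$. Bernardin, Gon\c calves and Sethuraman found the order of the Laplace transform of the occupation time variance when $1\le\alpha\le3/2$, and conjectured it when $\alpha>3/2$. We determine, for every $\alpha\ge1$, the exact asymptotics of the variance and the functional scaling limit.

The limit is Brownian at $\alpha=1$ and fractional Brownian for $1<\alpha<3/2$. At $\alpha=3/2$ it is a non-Gaussian self-similar process. For all $\alpha>3/2$, including jump laws of infinite variance, it is the time integral of the slope of the stationary KPZ fixed point at the origin.
\end{abstract}
\maketitle

\section{Introduction}

In the exclusion process on $\ZZ$, each particle tries at rate one to move by a displacement drawn from a law $p$, and stays put if the target is occupied. The Bernoulli measures are invariant. A basic question about the equilibrium dynamics is how the occupation time of a site fluctuates. It is most delicate when $p$ has a drift and the density is $1/2$, since density fluctuations are then not carried away from the site.

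This article concerns long-range laws, $p(y)$ of order $|y|^{-1-\alpha}$. How does the limit of the occupation time depend on $\alpha$? For which $\alpha$ does it feel the asymmetry? We first recall what is known.

\subsection{Connection with a second-class particle}
Put $\xi_x=2\eta(x)-1$, and let $R_t$ be the position of a second-class particle started at the origin. The basic coupling \cite{Li} gives
\begin{equation}\label{two}
\E[\xi_0(0)\,\xi_x(t)]=\PP(R_t=x).
\end{equation}
Hence, if $R_t$ spreads over distances $t^{1/z}$, the variance $\sigma_t^2$ of the occupation time should be of order $t^{2-1/z}$. Long jumps suggest $z=\alpha$, and the Kardar--Parisi--Zhang (KPZ) nonlinearity suggests $z=3/2$.

\subsection{Finite-range models and KPZ exponents}
For symmetric finite-range $p$, the occupation time converges to a fractional Brownian motion of index $3/4$ \cite{K,S,GJ1}. With a drift, the exponent $z=3/2$ is known for the diffusivity \cite{BS,QV}. The occupation time depends on the law of $R_t$ at a single point. For it, the published bounds are $t^{5/4}$ and $t^{3/2}$, the lower one in the sense of Laplace transforms \cite{B}. See \cite{GYZ} for a recent account.

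\subsection{Long-range models}
Let $L(\lambda)=\int_0^\infty e^{-\lambda t}\sigma_t^2dt$. In the asymmetric long-range model, Bernardin, Gon\c calves and Sethuraman \cite[Theorem 2.14]{BGS} showed that $L(\lambda)$ is of order $\lambda^{-2}|\log\lambda|$ for $\alpha=1$, and of order $\lambda^{1/\alpha-3}$ for $1<\alpha\le3/2$. For $\alpha>3/2$ they gave bounds with different exponents and conjectured the order $\lambda^{-7/3}$ \cite[Conjecture 2.17]{BGS}. They left the limit laws open for all $\alpha\ge1$.

The density field has been studied for $\alpha\le3/2$ \cite{GJ2,S2}. Its limit is Gaussian for $\alpha<3/2$. At $\alpha=3/2$, its limit points are energy solutions of a critical fractional Burgers equation. Uniqueness for such equations is treated in \cite{GP} in the subcritical range, and in \cite{GPP} up to criticality. See also \cite{CCGO}.

\subsection{Main results and methods}
Theorem \ref{main} gives the limit process and the asymptotics of $\sigma_t^2$, for all $\alpha\ge1$. Following \cite{GJ1}, we prove convergence of the density field, and then replace the occupation variable by a spatial average. For $\alpha\le3/2$ both steps use established methods, and the main new point is that the critical limit is not Gaussian. For $\alpha>3/2$ neither step follows from the symmetric part of the dynamics.

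For the first step we show that, on functions which increase with the height profile, a long jump acts as a string of short jumps plus extra noise. This traps the process between the totally asymmetric nearest-neighbor process (TASEP) and a weakly asymmetric one. The order on configurations was used in \cite{BLM}, and the inequality is in the spirit of those of Newman \cite{N} and Peres--Winkler \cite{PW}. Comparisons with TASEP through resolvents and through Duhamel's formula go back to \cite{QV,QS}, and loop decompositions to \cite{Va}.

For the second step we build test functions from the TASEP semigroup. Their energy along jumps of length $r$ is at most of order $r^{3/2}$, which is summable against $p$ exactly when $\alpha>3/2$. This estimate uses a resampling argument of the kind introduced in \cite{CH}, and the exit exponent of a walk in a cone (cf.\ \cite{DW}).

\subsubsection{Notation and plan of the article}
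Constants $c,C>0$ may change from line to line. We write $a\sim b$ if $a/b\to1$, $\|\cdot\|_q$ for $L^q$ norms, $\|\cdot\|=\|\cdot\|_2$, and $\osc$ for the oscillation. Numbered references to \cite{BGS} are to its first arXiv version.

Section 2 states the results and Section 3 collects tools. Section 4 contains the comparison results. Sections 5 and 6 treat $\alpha\le3/2$ and $\alpha>3/2$. The estimates on TASEP are proved in Appendix A.

\section{Definitions and main results}

Let $\alpha\ge1$, and let $p$ be a probability on $\ZZ\setminus\{0\}$ satisfying the following.
\begin{itemize}
\item[(H)] The sequences $p(r)$ and $p(-r)$, $r\ge1$, are non-increasing, and $r^{1+\alpha}p(\pm r)\to c_\pm$ with $c_++c_->0$. If $\alpha>1$, then $m=\sum yp(y)\ne0$.
\end{itemize}
This covers the one-dimensional model (LA) of \cite{BGS}, where $p(\pm r)=c_\pm r^{-1-\alpha}$, and also one-sided jumps. By reflection we take $m>0$. Let $s$ and $a$ be the symmetric and antisymmetric parts of $p$.

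Write $\nabla_{x,y}G(\eta)=G(\eta^{x,y})-G(\eta)$, where $\eta^{x,y}$ is $\eta$ with the values at $x,y$ exchanged. The generator is
\[
\cL=\sum_rp(r)\cL_r,\qquad\cL_r=\sum_x\cL_{x\to x+r},\qquad\cL_{x\to y}=\eta(x)(1-\eta(y))\nabla_{x,y}.
\]
Its semigroup is $P_t$. The process starts from the Bernoulli measure $\nu=\nu_{1/2}$, and $\la\cdot,\cdot\ra$ is the scalar product of $L^2(\nu)$. Put
\[
\Gamma_f(t)=\int_0^tf(\eta_u)du,\qquad\sigma_t^2(f)=\E\,\Gamma_f(t)^2 .
\]
A centered local function $f$ has \emph{degree one} if $b_f=\frac12\frac d{d\rho}\int fd\nu_\rho\big|_{\rho=1/2}$ is nonzero. For the occupation function $f=\eta(0)-1/2$ we have $b_f=1/2$.

Let $z=\min(\alpha,3/2)$ and $H=1-1/(2z)$. For $\alpha<2$, let
\[
c_\alpha=(c_++c_-)\int_0^\infty(1-\cos y)\,y^{-1-\alpha}dy,\qquad\omega(k)=c_\alpha|k|^\alpha .
\]
The density field, on Schwartz functions $\varphi$, is
\[
Y_t^N(\varphi)=N^{-1/2}\sum_x\varphi(x/N)\,\xi_x(N^zt).
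\]
Fix a smooth even $\vartheta:\RR\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ off $[-1,1]$. Define $\varphi_\ve$ by $\hat\varphi_\ve(k)=\vartheta(\ve k)$. For a field $Y$, we write $\int_0^tY_u(0)du$ for the $L^2$ limit of $\int_0^tY_u(\varphi_\ve)du$ as $\ve\downarrow0$, when it exists.

\subsection{Previous work on nearest-neighbor models}
Let $\mathfrak h$ be the KPZ fixed point of \cite{MQR}, started from a two-sided Brownian motion of variance $2$. Put
\[
\cY_t=2^{-1/2}\partial_x\mathfrak h(\sqrt2mt,\cdot),\qquad\cL^\ve=m\cL_1+\ve\sqrt N(\cL_1+\cL_{-1}).
\]
Each $\cY_t$ is a standard white noise, and $\cL^0$ generates TASEP. Superscripts $0$ and $\ve$ will refer to these dynamics. We use the following known facts, with $z=3/2$.

\begin{proposition}\label{known}
\begin{enumerate}
\item Under $\cL^0$, the finite-dimensional distributions of $Y^N$ converge to those of $\cY$ \cite{MQR}. Also $\E^0R_t^2\le Ct^{4/3}$ for $t\ge1$ \cite{BS}.
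\item Under $\cL^\ve$, $\ve>0$, the field $Y^N$ converges to the stationary solution $Y^\ve$ of
\[
\partial_tY=\ve\partial_x^2Y+\tfrac m2\partial_xY^2+\sqrt{2\ve}\,\partial_x\dot W
\]
\cite{BG}. As $\ve\downarrow0$, $(Y_0^\ve,Y_t^\ve)$ converges in law to $(\cY_0,\cY_t)$ \cite{QS,Vi,W}. For each $t>0$, $\limsup_{\ve\downarrow0}\limsup_NN^{-2}\E^\ve R^2_{N^{3/2}t}<\infty$ \cite{BQS}.
\item The covariance kernel of $\cY_t$ and $\cY_0$ is $\ell_t^{-1}f_{\rm KPZ}((x-y)/\ell_t)$. Here $\ell_t=(\sqrt2mt)^{2/3}$, and $f_{\rm KPZ}$ is the Pr\"ahofer--Spohn scaling function, a continuous probability density \cite{PS,FS,BFP}.
\end{enumerate}
\end{proposition}

\subsection{Scaling limits}
Let $a_T=\sqrt{T\log T}$ if $\alpha=1$, and $a_T=T^H$ if $\alpha>1$.

\begin{theorem}\label{main}
Assume (H), and let $f$ be a local function of degree one. As $T\to\infty$,
\[
a_T^{-1}\Gamma_f(T\,\cdot)\Rightarrow b_fZ\quad\text{and}\quad\sigma_T^2(f)\sim b_f^2\,v\,a_T^2 .
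\]
The first convergence is weak, in the uniform topology on compact time intervals, and $v=\E Z(1)^2\in(0,\infty)$. The limit is as follows.
\begin{enumerate}
\item If $\alpha=1$, then $Z$ is a Brownian motion and $v=2/(\pi c_1)$.
\item If $1<\alpha<3/2$, then $Z$ is a fractional Brownian motion of index $1-1/(2\alpha)$, and
\[
v=\frac{\alpha^2}{\pi(\alpha-1)(2\alpha-1)}\int_\RR e^{-\omega(k)}dk .
\]
\item If $\alpha=3/2$, then $Z(t)=\int_0^tY_u(0)du$, where $Y$ is the stationary solution, constructed in Section \ref{field}, of
\[
\partial_tY=-\omega(i\partial_x)Y+\tfrac m2\partial_xY^2+\sqrt{2\omega(i\partial_x)}\,\dot W .
\]
The process $Z$ is self-similar of index $2/3$, and $\E e^{\beta Z(1)^2}<\infty$ for every $\beta$. In particular $Z(1)$ is not Gaussian.
\item If $\alpha>3/2$, then $Z(t)=\int_0^t\cY_u(0)du$, and
\[
v=\tfrac92\,(\sqrt2\,m)^{-2/3}f_{\rm KPZ}(0).
\]
\end{enumerate}
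\end{theorem}

\subsection{Role of $\alpha=3/2$}
Below $3/2$ the limit depends only on the tail of $s$, and above $3/2$ it depends only on the drift $m$. At $3/2$, the variance has the same order as for symmetric jumps, but the Gaussian limit of the symmetric model is lost.

\begin{remark}
Parts (3) and (4) give $\int_0^\infty e^{-\lambda t}\sigma_t^2(f)dt\sim C\lambda^{-7/3}$ for all $\alpha\ge3/2$. This contains the one-dimensional case of \cite[Conjecture 2.17]{BGS}. We do not treat $d=2$. Monotonicity of the rates is essential to our proof only in the identification of the limit in part (4).
\end{remark}

\section{Tools}

\subsection{Resolvent norms}
Let $\cS$ and $\cA$ be the symmetric and antisymmetric parts of $\cL$. Call $G$ \emph{regular} if $\sum_x\|D_xG\|_\infty<\infty$, where $D_xG$ is the change in $G$ when site $x$ is filled. Regular functions form a core, which is preserved by all the semigroups considered \cite{Li}. Put
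\[
\cE_r(G)=\sum_x\|\nabla_{x,x+r}G\|^2,\qquad\cD(G)=\la G,-\cS G\ra=\frac12\sum_{r\ge1}s(r)\cE_r(G),
\]
and $\|G\|^2_{\pm1,\lambda}=\la G,(\lambda-\cS)^{\pm1}G\ra$. Also let
\[
\tn G_\lambda^2=\la G,(\lambda-\cL)^{-1}G\ra=\|(\lambda-\cL^*)^{-1}G\|^2_{1,\lambda}.
\]
This is a norm, and $\tn G_\lambda\le\|G\|_{-1,\lambda}$. By \cite{S} (see \cite[Lemma 3.1]{BGS}), for centered $G$,
\begin{equation}\label{var}
\sigma_t^2(G)\le10\,t\,\tn G^2_{1/t}.
\end{equation}
Adding Dynkin's formulas for the process and its time reversal gives
\begin{equation}\label{fb}
-2\int_0^t\cS G(\eta_u)du=\cM_t+\cM_t^*,
\end{equation}
where $\cM$ is a martingale and $\cM^*_t$ is an increment of a backward martingale. Writing $g=(t^{-1}-\cS)G$ and using Doob's inequality, we get
\begin{equation}\label{max}
\E\sup_{u\le t}\Gamma_g(u)^2\le Ct\|g\|^2_{-1,1/t}.
\end{equation}

If $f$ has degree one, then $g=f-b_f\xi_0$ has degree at least two. By \cite[Theorems 2.6, 2.9]{BGS}, $\|g\|^2_{-1,\lambda}$ is bounded for $\alpha<2$ and is $O(|\log\lambda|)$ otherwise. These bounds depend only on the order of $s$. By \eqref{max}, it suffices to prove Theorem \ref{main} for $f=\xi_0$.

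\subsection{Fourier estimates}
Let $\theta(k)=\sum s(y)(1-\cos ky)$ and $\hat a(k)=\sum a(y)\sin ky$. Then $\theta(k)\ge c|k|^{\min(\alpha,2)}$ on $[-\pi,\pi]$. If $\alpha<2$, then $\theta(k)\sim\omega(k)$ as $k\to0$. For symmetric $w\in\ell^2(\ZZ^2)$, put
\[
J(w)=\sum_{x\ne y}w(x,y)\xi_x\xi_y+\sum_xw(x,x)\xi_x\xi_{x+1}.
\]
Let $\Phi=\sum\phi(x)\xi_x$. The operator $\cS$ multiplies $\hat\phi$ by $-\theta$. Since $4\eta(x)(1-\eta(y))=1+\xi_x-\xi_y-\xi_x\xi_y$, we have $\cA\Phi=-\frac12J(w)$, where $w(x,y)=a(y-x)(\phi(y)-\phi(x))$ and
\begin{equation}\label{Aphi}
\hat w(k_1,k_2)=i\big(\hat a(k_1)+\hat a(k_2)\big)\hat\phi(k_1+k_2).
\end{equation}
We use the following version of the free particle bound of \cite{BGS}:
\begin{equation}\label{free}
\|J(w)\|^2_{-1,\lambda}\le C\iint_{[-\pi,\pi]^2}\frac{|\hat w(k_1,k_2)|^2}{\lambda+\theta(k_1)+\theta(k_2)}\,dk_1dk_2 .
\end{equation}
To prove it, test against $G=\sum_{x<y}g(x,y)\xi_x\xi_y$. Extend $g$ symmetrically, with $g(y,y)=g(y+1,y)$. Then $\la J(w),G\ra=\sum wg$. The energy of $g$ for two independent walks has the extra terms $s(y-x)(g(y+1,y)-g(x,y))^2$. These vanish if $x=y+1$, and otherwise $s(y-x)\le Cs(y+1-x)$. So this energy is at most $C\cD(G)$, and \eqref{free} follows by duality.

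\subsection{Reduction to the density field}
For $\ell\ge1$, let $\Phi_\ell=\sum_x\varphi_\ell(x)\xi_x$. Its coefficients have Fourier transform $\vartheta(\ell k)$.

\begin{proposition}\label{reduce}
Let $\alpha>1$, and suppose the following.
\begin{itemize}
\item[(F)] The finite-dimensional distributions of $Y^N$ converge to those of a field $Y$ which is $L^2$-continuous in time.
\item[(B)] For some $\gamma>0$ and all $1\le\ell\le t^{1/z}$, $\sigma_t^2(\xi_0-\Phi_\ell)\le Ct^{2H}(\ell\,t^{-1/z})^\gamma$.
\end{itemize}
Then $Z(t)=\int_0^tY_u(0)du$ exists and is $H$-self-similar, with $\E Z(1)^2>0$. The two convergences of Theorem \ref{main} hold with this $Z$.
\end{proposition}

\begin{proof}
Take $\ell=t^{1/z}$ in (B) and use $\sigma_t^2(\Phi_\ell)\le Ct^2/\ell$. This gives $\sigma_t^2(\xi_0)\le Ct^{2H}$ for $t\ge1$, and the bound is trivial for $t\le1$. As $2H>1$, Kolmogorov's criterion gives tightness.

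Let $T=N^z$. Then $T^{-H}\Gamma_{\Phi_{\ve N}}(Tt)=\int_0^tY^N_u(\varphi_\ve)du$. The moments of $Y_u^N(\varphi)$ are bounded, so covariances converge in (F). By approximation with Riemann sums, these integrals converge jointly in law, and in second moment, to $Z_\ve(t)=\int_0^tY_u(\varphi_\ve)du$. By (B), they are within $C_t\ve^{\gamma/2}$ of $T^{-H}\Gamma_{\xi_0}(Tt)$ in $L^2$. So $Z_\ve(t)$ is Cauchy in $L^2$, and both convergences follow. Self-similarity is a consequence of the convergence.

Finally, $\sigma_t^2(\Phi_\ell)$ is the integral of $\vartheta(\ell k)^2$ against the spectral measure of the stationary sequence $(\Gamma_{\xi_x}(t))_x$. Hence $\E Z(t)^2\ge\E Z_1(t)^2$, which is positive for small $t$ by continuity.
\end{proof}

\section{Comparison results}

In this section $\alpha>1$. Let $\delta_xG(\eta)$ be the value of $G$ with $(1,0)$ at the sites $(x,x+1)$, minus its value with $(0,1)$ there. A leftward jump of length $r$ can be realized by $r$ exchanges $01\to10$. So the increment of $G$ under a leftward jump is a sum of $r$ values of $\delta G$. We say that $G$ \emph{dominates} $F$ if $|\delta F|\le\delta G$ everywhere.

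\begin{lemma}\label{order}
For regular $G$ we have $\delta P_tG=\vec P_t\,\delta G$, where $\vec P_t$ is a positivity preserving semigroup on bounded functions of $(x,\eta)$. It is bounded, locally uniformly in $t$, in the norms $\|\sup_\eta|\cdot|\,\|_{\ell^q}$, $1\le q\le\infty$. In particular $P_t$ preserves domination. The same holds for $P_t^*$ and $P_t^\ve$.
\end{lemma}

\begin{proof}
Let $\eta$ and $\eta'$ carry $10$ and $01$ at $(x,x+1)$, and agree elsewhere. We compute $\cL G(\eta)-\cL G(\eta')$. Jumps avoiding these two sites contribute $\cL^{(x)}\delta_xG$, where $\cL^{(x)}$ generates exclusion on the other sites. Jumps between the two sites contribute $-(p(1)+p(-1))\delta_xG$.

Fix a third site $y$. In each of $\eta,\eta'$, exactly one jump between $y$ and $\{x,x+1\}$ is possible. The two jumps have the same direction and lead to the same configuration $\zeta$. Let $q,q'$ be their rates. If they go to the right, the one in $\eta'$ is shorter, so $q'\ge q$. They then contribute
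\[
-q'\delta_xG+(q'-q)\big(G(\eta)-G(\zeta)\big).
\]
If they go to the left, then $q\ge q'$ and they contribute $-q\,\delta_xG+(q-q')(G(\zeta)-G(\eta'))$. In both cases the last bracket is an increment under a leftward jump.

Hence $\delta_x\cL G=(\cL^{(x)}-C)\delta_xG+(\mathcal K\delta G)_x$ with $\mathcal K$ a positive operator. Since $\sum_rr|p(\pm r)-p(\pm(r+1))|<\infty$, $\mathcal K$ is dominated by convolution in $x$ with a summable kernel. Variation of constants and Picard iteration give the claims.
\end{proof}

\begin{lemma}\label{loops}
Let $\cQ(u,g)=\la u,(\cL^0-\cL)g\ra$. This form is a positive combination of expectations of products of two increments, one of $u$ and one of $g$, each under a leftward jump. Thus $|\cQ(u,g)|\le\cQ(U,G)$ if $U$ dominates $u$ and $G$ dominates $g$. Moreover,
\begin{equation}\label{sector}
|\cQ(u,g)|\le C\,\cD(u)^{1/2}\cD(g)^{1/2}.
\end{equation}
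\end{lemma}

\begin{proof}
Take $x<y<y'$. Condition on the other sites and on the number of particles at these three. If this number is one or two, there are three equally likely states. Label them $1,2,3$, so that $1\to2\to3$ are rightward jumps. Summed over the states, the form of $\cL_{x\to y}+\cL_{y\to y'}-\cL_{x\to y'}$ is
\[
u_1(g_2-g_1)+u_2(g_3-g_2)-u_1(g_3-g_1)=(u_1-u_2)(g_2-g_3).
\]
For the reversed jumps we get $(u_2-u_3)(g_1-g_2)$. So, for $r\ge2$, the form of $\mathcal T_{\pm r}=\cL_{\pm\lfloor r/2\rfloor}+\cL_{\pm\lceil r/2\rceil}-\cL_{\pm r}$ is of the stated type. It also satisfies \eqref{sector} with $\cE_{\lfloor r/2\rfloor}+\cE_{\lceil r/2\rceil}$ in place of $\cD$.

Halving repeatedly, we write $r\cL_{\pm1}-\cL_{\pm r}$ as a sum of such operators. With $m_-=\sum_{r\ge1}rp(-r)$, this gives
\[
\cL^0-\cL=-m_-(\cL_1+\cL_{-1})+\sum_{|r|\ge2}\varpi(r)\mathcal T_r,\qquad\varpi\ge0 .
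\]
The first term is also of the stated type. After $j$ halvings, a jump of length $r'$ has at most $2^j$ pieces, and one of them has length $r$ only if $|r'-2^jr|<2^j$. Therefore
\[
\varpi(\pm r)\le C\sum_j4^j(2^jr)^{-1-\alpha}\le Cr^{-1-\alpha}.
\]
Schwarz's inequality gives \eqref{sector}.
\end{proof}

Now let $\phi$ be bounded and non-increasing. The series $\Phi=\sum\phi(x)\xi_x$ need not converge, but $\delta\Phi\ge0$ makes sense. We put $\delta P_t\Phi=\vec P_t\delta\Phi$, which defines all increments of $P_t\Phi$. Let
\[
V_t=\E\,\|\phi(\cdot+R_t)-\phi\|^2_{\ell^2},
\]
and define $V_t^\ve$ likewise for $\cL^\ve$.

\begin{lemma}\label{duhamel}
We have
\begin{equation}\label{duh}
V_t-V_t^\ve\le2\int_0^t\cQ(P_u^*\Phi,P^\ve_{t-u}\Phi)\,du,\qquad\text{with equality if }\ve=0 .
\end{equation}
Moreover, for each of the dynamics $P_t,P_t^*,P_t^\ve$, with its own Dirichlet form and its own $V_t$,
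\begin{equation}\label{energy}
2\int_0^t\cD(P_u\Phi)du\le V_t,\qquad\cE_r(P_t\Phi)\le2r(\osc\phi)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is any finitely supported function. By \eqref{two}, $V_t=2\|\Phi\|^2-2\la\Phi,P_t\Phi\ra$. So
\[
V_t-V_t^\ve=2\int_0^t\la P_u^*\Phi,(\cL^\ve-\cL)P^\ve_{t-u}\Phi\ra du,\qquad2\int_0^t\cD(P_u\Phi)du=\|\Phi\|^2-\|P_t\Phi\|^2\le V_t .
\]
For monotone $\phi$, apply this to $\phi_n=(1-|x|/n)_+\phi$. The gradients of $\phi_n$ converge in $\ell^2$ and are bounded in $\ell^1$. By Lemma \ref{order}, $\cE_r(P_u\Phi_n-P_u\Phi)$ tends to $0$ and is at most $C_tr$. Since $\sum rs(r)<\infty$ and $\E|R_t|<\infty$, we may pass to the limit using \eqref{sector}. In the limit both functions have nonnegative $\delta$, so the term $\ve\sqrt N(\cL_1+\cL_{-1})$ contributes a nonpositive amount. This proves \eqref{duh} and the first part of \eqref{energy}.

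By the basic coupling, $D_xP_t\Phi$ is twice an average of values of $\phi$. So $|\nabla_{x,x+r}P_t\Phi|\le2\osc\phi$. Since $\delta P_t\Phi\ge0$, we also have
\[
\|\nabla_{x,x+r}P_t\Phi\|_1=\E[\phi(x+R_t)-\phi(x+r+R_t)],
\]
which sums over $x$ to $r\osc\phi$.
\end{proof}

\begin{proposition}\label{newman}
Let $t_0<\dots<t_n$. Let $F_0,\dots,F_n$ be regular complex functions, bounded by $1$ and dominated by $\Phi$. Then
\[
\Big|\E\prod_jF_j(\eta_{t_j})-\E^0\prod_jF_j(\eta_{t_j})\Big|\le\frac12\sum_{i<l}\big(V_{t_l-t_i}-V^0_{t_l-t_i}\big).
\]
\end{proposition}

\begin{proof}
Run $\cL$ up to time $t$ and $\cL^0$ afterwards. For $t_j<t<t_{j+1}$, the expectation of the product is $\la u_t,g_t\ra$, where
\[
u_t=P^*_{t-t_j}\big(F_jP^*_{t_j-t_{j-1}}(F_{j-1}\cdots)\big),\qquad g_t=P^0_{t_{j+1}-t}\big(F_{j+1}P^0_{t_{j+2}-t_{j+1}}(F_{j+2}\cdots)\big).
\]
Its derivative in $t$ is $-\cQ(u_t,g_t)$. For functions bounded by $1$, we have $|\delta(FG)|\le|\delta F|+|\delta G|$. So, by Lemma \ref{order}, $u_t$ is dominated by $\sum_{i\le j}P^*_{t-t_i}\Phi$, and $g_t$ by $\sum_{l>j}P^0_{t_l-t}\Phi$. Apply Lemma \ref{loops}, integrate in $t$, and use \eqref{duh}.
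\end{proof}

\section{Proof of results: $1\le\alpha\le3/2$}

\subsection{Proof of Theorem \ref{main}, part (1)}
Let $\lambda=1/T$ and $\Phi=(\lambda-\cS)^{-1}\xi_0$, so that $\hat\phi=1/(\lambda+\theta)$. Then $\|\Phi\|^2\le CT$ and $\cD(\Phi)\sim\log T/(\pi c_1)$. Since $|\hat a(k_1)+\hat a(k-k_1)|\le C|k|\log(10/|k|)$, \eqref{Aphi} and \eqref{free} give
\[
\|\cA\Phi\|^2_{-1,\lambda}\le C\int_{-\pi}^\pi|\hat\phi(k)|^2k^2\log^3(10/|k|)\,dk\le C .
\]
As $\xi_0=\lambda\Phi+\cA\Phi-\cL\Phi$, the variable $\Gamma_{\xi_0}(Tt)$ differs from the Dynkin martingale $\cM_{Tt}$ of $\Phi$ by $O(\sqrt T)$ in $L^2$.

The bracket of $\cM$ grows at a rate with mean $2\cD(\Phi)$. Changing $\eta(x)$ alters this rate by at most $C\gamma_x$, where $\gamma_x=\sum_ys(y-x)(\phi(y)-\phi(x))^2$. We have $|\phi(y)-\phi(x)|\le C\log(1+|y-x|)$, so $\gamma_x\le C$. Also $\sum\gamma_x\le C\log T$. By the Efron--Stein inequality, the rate has variance $O(\log T)$. The jumps of $\cM$ are $O(\log T)$.

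The martingale invariance principle now applies to $a_T^{-1}\cM_{T\cdot}$, and in the same way to the backward martingale. This gives the finite-dimensional limits and the variance. Tightness follows from $\xi_0=\lambda\Phi-\cS\Phi$ and \eqref{fb}. \qed

\subsection{The density field}\label{field}
Let $1<\alpha\le3/2$. Put $\kappa=m/2$ if $\alpha=3/2$, and $\kappa=0$ otherwise. Condition (B) follows from \eqref{var}, since $\|\xi_0-\Phi_\ell\|^2_{-1,\lambda}\le C\ell^{\alpha-1}$. Condition (F) is essentially contained in \cite{GJ2,GPP}. We give a proof, by the graded sector method of \cite{SVY}, because its objects are needed in Section \ref{tails}.

\emph{Step 1: the limiting operator.} Let $\cP$ be the polynomials $F$ in finitely many values $Y(\varphi_j)$ of a white noise, with $\hat\varphi_j\in C_c^\infty(\RR\setminus\{0\})$. Let $\mathbf S$ multiply the Fourier kernel of the $n$-th chaos by $-\sum_{i\le n}\omega(k_i)$. For fixed $\lambda>0$, let $\mathbf H_\pm$ be the spaces with norms $\|F\|_\pm^2=\la F,(\lambda-\mathbf S)^{\pm1}F\ra$.

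Let $B(g)=\int g\,{:}Y^2{:}$ be the second chaos element with kernel $\hat g(k_1+k_2)$. Since $\alpha>1$, we have $\|B(g)\|_-\le C\|g\|_{L^2}$. By hypercontractivity and Leibniz's rule, $\|FG\|_+\le C\|F\|_+\|G\|_+$ for $F,G$ of bounded degree. By duality,
\begin{equation}\label{mult}
\|FQ\|_-\le C_F\|Q\|_-\qquad\text{for $F\in\cP$ and $Q$ in the second chaos.}
\end{equation}
So $\mathbf LF=\mathbf SF-\kappa\sum_j\partial_jF\,B(\varphi_j')$ is a well defined element of $\mathbf H_-$.

Let $D_x$ here be the Malliavin derivative, and put $\mathsf b(G,F)=\E\int D_xD_xG\ \partial_xD_xF\,dx$. Two Gaussian integrations by parts give
\[
\la G,\mathbf LF\ra=\la G,\mathbf SF\ra-\kappa\big[\mathsf b(G,F)-\mathsf b(F,G)\big].
\]
The term with three derivatives on $F$ is a total derivative in $x$ and drops out.

Let $\alpha=3/2$, and let $F,G$ lie in the chaoses $n$ and $n+1$. Write $\hat D_k$ for the Fourier transform of $D_x$. Schwarz's inequality gives
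\begin{align*}
|\mathsf b(G,F)|^2&\le C\iint(\omega(k_1)+\omega(k_2))\|\hat D_{k_1}\hat D_{k_2}G\|^2\cdot\iint\frac{(k_1+k_2)^2\|\hat D_{k_1+k_2}F\|^2}{\omega(k_1)+\omega(k_2)}\\
&\le Cn\|G\|_+^2\|F\|_+^2,
\end{align*}
because $k^2\int dk_1/(\omega(k_1)+\omega(k-k_1))=C\omega(k)$.

We claim that $(\lambda-\mathbf L)\cP$ is dense in $\mathbf H_-$. Let $U\in\mathbf H_+$ annihilate it, and let $U_n$ be its chaos components. By continuity we may test with $U_{\le n}$. This gives
\[
\|U_{\le n}\|_+^2=-\kappa\,\mathsf b(U_{n+1},U_n)\le C\sqrt n\,\big(\|U_n\|_+^2+\|U_{n+1}\|_+^2\big).
\]
The right side vanishes along a subsequence, so $U=0$. Since $\|F\|_+\le\|(\lambda-\mathbf L)F\|_-$, the inverse of $\lambda-\mathbf L$ extends to a contraction $\mathbf R_\lambda:\mathbf H_-\to\mathbf H_+$.

\emph{Step 2: consistency.} Let $F^N$ be $F$ evaluated on $Y^N$, and let $\|\cdot\|_{\pm,N}$ be the norms built from $\lambda-N^\alpha\cS$. Put $B_N(\varphi)=-N^\alpha\cA\,Y^N(\varphi)$. In every $L^q$,
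\begin{equation}\label{taylor}
N^\alpha\cS F^N=(\mathbf SF)^N+o(1),\qquad N^\alpha\cL F^N=(\mathbf SF)^N-\sum_j(\partial_jF)^NB_N(\varphi_j)+o(1).
\end{equation}
Indeed, the jumps of $Y^N(\varphi_j)$ are $O(N^{-1/2})$, so we may stop Taylor's expansion at second order. The second order coefficients are
\[
4N^{\alpha-1}\sum_{x,y}p(y-x)\eta(x)(1-\eta(y))\big(\varphi_i(\tfrac yN)-\varphi_i(\tfrac xN)\big)\big(\varphi_j(\tfrac yN)-\varphi_j(\tfrac xN)\big).
\]
They are bounded, their means tend to $2\la\varphi_i,\omega\varphi_j\ra$, and their variances are $O(1/N)$ by the Efron--Stein inequality.

It follows that $\limsup\|F^N\|_{-,N}\le\|F\|_-$ for $F\in(\lambda-\mathbf S)\cP$. By density in $L^2$, this holds for all $F\in\cP$. The proof of \eqref{mult}, with Bonami's inequality, also applies to $\|\cdot\|_{-,N}$, uniformly in $N$.

By \eqref{Aphi}, the rescaled kernel of $B_N(\varphi)$ is
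\[
\tfrac i2N^{\alpha-1/2}\big(\hat a(k_1/N)+\hat a(k_2/N)\big)\hat\varphi(k_1+k_2),\qquad k_1+k_2\text{ taken mod }2\pi N .
\]
It is bounded by $C|(k_1+k_2)\hat\varphi(k_1+k_2)|$ and tends to the kernel of $\kappa B(\varphi')$. If $Q\in\cP$ is in the second chaos, then $Q^N$ is within $O(N^{-1/2})$, in $L^2$, of $J$ applied to its sampled kernel. So \eqref{free} and dominated convergence give
\begin{equation}\label{BN}
\limsup_N\|B_N(\varphi)-Q^N\|_{-,N}\le C\|\kappa B(\varphi')-Q\|_- .
\end{equation}
Approximate each $\kappa B(\varphi_j')$ by such a $Q$, and combine these facts. For $F,G\in\cP$ we obtain
\begin{equation}\label{cons}
\limsup_N\|(\lambda-N^\alpha\cL)F^N-G^N\|_{-,N}\le\|(\lambda-\mathbf L)F-G\|_- .
\end{equation}

\emph{Step 3: convergence.} Write $G_N\to G$ if $\limsup\|G_N-F^N\|\le\|G-F\|$ for all $F\in\cP$. By the central limit theorem, this convergence is preserved under multiplication by $e^{iY(\varphi)}$. By \eqref{cons} and the density of the range, $G_N\to G$ implies $(\lambda-N^\alpha\cL)^{-1}G_N\to\mathbf R_\lambda G$.

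Hence the Laplace transforms of $\E\prod_je^{iY^N_{t_j}(\varphi_j)}$, in the variables $t_j-t_{j-1}$, converge. Dynkin's formula, \eqref{var} and \eqref{BN} give $\|Y_t^N(\varphi)-Y_0^N(\varphi)\|^2\le C_\varphi t$ for $t\le1$. So these expectations are equicontinuous in the times, and converge pointwise. This proves (F), first for our test functions and then for all by density in $L^2$. The limit $Y$ is the stationary process with resolvent $\mathbf R_\lambda$. For $\alpha=3/2$, it is the solution meant in Theorem \ref{main}.

If $\alpha<3/2$, then $\mathbf R_\lambda=(\lambda-\mathbf S)^{-1}$, and $Y$ is the Gaussian process whose modes have covariance $e^{-t\omega(k)}$. Then $Z$ is Gaussian with stationary increments, and
\[
\E Z(t)^2=\frac1\pi\int_0^t(t-u)\int_\RR e^{-u\omega(k)}dk\,du=v\,t^{2H}.
\]
With Proposition \ref{reduce}, this proves part (2), and part (3) except for the tail bound.

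\subsection{The tails at $\alpha=3/2$}\label{tails}
Take $\lambda=1$ and write $I(G)=\int_0^1G(Y_u)du$. For $G$ in the chaos $n\in\{1,2\}$, we claim that
\begin{equation}\label{mom}
\|I(G)\|_q\le Cq^{n/2}\|G\|_-,\qquad q>2 .
\end{equation}
By density, take $G=(1-\mathbf S)F$ with $F\in\cP$. The term $I(F)$ is bounded by hypercontractivity. For $I(\mathbf SF)$, apply \eqref{fb} to $F^N$, together with the inequality \cite{Pi}
\[
\|\cM_1\|_q\le C\sqrt q\,\|\la\cM\ra_1\|_{q/2}^{1/2}+Cq\Big(\E\sum|\Delta\cM|^q\Big)^{1/q}.
\]
The last term vanishes as $N\to\infty$. As in \eqref{taylor}, the rates of the brackets tend to $2\|\omega^{1/2}DF\|_{L^2(\RR)}^2$. The $L^{q/2}$ norm of this variable is at most $Cq^{n-1}\|F\|_+^2$. Fatou's lemma gives \eqref{mom}.

Thus $I$ extends to these two chaoses of $\mathbf H_-$, and $Z(1)=I(Y(0))$. Define the seminorms $[X]_n=\limsup_{q\to\infty}q^{-n/2}\|X\|_q$. By \eqref{mom}, $[I(G)]_n\le C\|G\|_-$.

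By \eqref{BN}, $\int_0^1B_N(\varphi)du$ converges in law to $\kappa I(B(\varphi'))$. By Dynkin's formula, it is the sum of terms linear in the field and a martingale with bounded bracket and vanishing jumps. So $[I(B(\varphi'))]_1<\infty$, where we use $\kappa\ne0$. In particular $[I(B(\varphi'))]_2=0$. The functions $\varphi'$ are dense in $L^2(\RR)$, and therefore
\[
[I(B(g))]_2=0\qquad\text{for every }g\in L^2(\RR).
\]

Let $g$ be a smooth, compactly supported probability density, and put
\[
B_\ve(g)=\int g(x)\big(Y(\varphi_\ve(\cdot-x))^2-\|\varphi_\ve\|^2\big)dx .
\]
Then $B_\ve(g)\to B(g)$ in $\mathbf H_-$. By Jensen's inequality, $I(Y(g*\varphi_\ve))^2\le I(B_\ve(g))+\|\varphi_\ve\|^2$. Hence
\[
[I(Y(g*\varphi_\ve))]_1^2\le[I(B_\ve(g))]_2\le C\|B_\ve(g)-B(g)\|_- .
\]
Letting $\ve\downarrow0$ gives $[I(Y(g))]_1=0$. Letting $g$ tend to the Dirac mass gives $\|Z(1)\|_q=o(\sqrt q)$. So $\E e^{\beta Z(1)^2}<\infty$ for all $\beta$. Since $v>0$, $Z(1)$ is not Gaussian. \qed

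\section{Proof of results: $\alpha>3/2$}

\subsection{Proof of (F)}
Let $F_j=e^{iY^N(\varphi_j)}$. Choose a smooth, bounded function $\psi$ with $-\psi'\ge\max_j|\varphi_j'|$ and $\psi'$ bounded. Put $\phi(x)=\psi(x/N)$. Then $N^{-1/2}\Phi$ dominates each $F_j$. By Propositions \ref{newman} and \ref{known}(1), it suffices to show that
\begin{equation}\label{goal}
\limsup_NN^{-1}(V_t-V_t^0)\le0,\qquad t=\tau N^{3/2},\quad\tau>0\text{ fixed}.
\end{equation}

We have $N^{-1}V_t^\ve=\E^\ve\Upsilon_N(R_t/N)$, where $\Upsilon_N(y)$ is at most $C|y|$ and converges locally uniformly to $\|\psi(\cdot+y)-\psi\|^2_{L^2}$. By \eqref{two}, the law of $R_t/N$ is determined by the covariances of the field. Proposition \ref{known} gives convergence of these covariances and uniform integrability of $R_t/N$. Hence
\begin{equation}\label{same}
\lim_{\ve\downarrow0}\limsup_NN^{-1}V_t^\ve=\lim_NN^{-1}V_t^0<\infty .
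\end{equation}

Fix a small $\ve>0$. By \eqref{energy}, $\int_0^t\cE_1(P_u^\ve\Phi)du\le C_\ve\sqrt N$. For $r\le N$, use the bound $\cE_r\le4r^2\cE_1$, obtained by writing an exchange as $2r-1$ nearest-neighbor ones. For $r>N$, use the second part of \eqref{energy}. Since $\alpha>3/2$,
\[
\int_0^t\cD(P_u^\ve\Phi)du\le C_\ve\sqrt N\sum_{r\le N}r^2s(r)+CN^{3/2}\sum_{r>N}rs(r)=o(N).
\]
Now \eqref{duh}, \eqref{sector} and \eqref{energy} give $V_t\le V_t^\ve+o(\sqrt N)\sqrt{V_t}$. So $\limsup V_t/N\le\limsup V_t^\ve/N$, and \eqref{same} yields \eqref{goal}. This proves (F) with $Y=\cY$.

\subsection{Proof of (B)}
Let $f_\ell=\Phi_\ell-\Phi_{2\ell}$, so that $\|f_\ell\|^2\le C/\ell$. The following estimates on TASEP are proved in Appendix A.

\begin{proposition}\label{tasep}
For all $\ell,r,K\ge1$, $t>0$ and $n\ge1$,
\begin{align}
\cE_r(P_t^0f_\ell)&\le C\,r^{3/2}\ell^{-2}t^{-1/3},\label{grad}\\
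\|P_T^0f_\ell\|^2&\le C_n\,\ell^{-1}K^{-n}\qquad\text{for }T=(K\ell)^{3/2}/m.\label{smooth}
\end{align}
\end{proposition}

Suppose that $f=-\cL^0g+e$ with $g$ regular. Let $u=(\lambda-\cL^*)^{-1}f$. Then
\[
\tn f_\lambda^2=\la u,f\ra=\la u,e\ra-\cQ(u,g)-\lambda\la u,g\ra+\la f,g\ra,\qquad\la f,g\ra=\la e,g\ra+\la g,-\cL^0g\ra .
\]
Since $\|u\|_{1,\lambda}=\tn f_\lambda$, \eqref{sector} and Schwarz's inequality give
\begin{equation}\label{test}
\tn f_\lambda^2\le C\big(\cD(g)+\lambda\|g\|^2+\lambda^{-1}\|e\|^2\big).
\end{equation}

Let $\lambda=N^{-3/2}$ and $1\le\ell\le N$. Take
\[
K=(N/\ell)^{1/12},\qquad f=f_\ell,\qquad g=\int_0^TP_t^0f_\ell\,dt,\qquad e=P_T^0f_\ell,
\]
with $T$ as in \eqref{smooth}. Since $\sum r^{3/2}s(r)<\infty$, \eqref{grad} and Minkowski's inequality give $\cD(g)\le C\ell^{-2}T^{5/3}\le CK^{5/2}\ell^{1/2}$. Also $\lambda\|g\|^2\le C\lambda T^2/\ell\le CK^3\ell^{1/2}$. By \eqref{smooth}, $\lambda^{-1}\|e\|^2\le CN^{3/2}\ell^{-1}K^{-15}$. Therefore
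\[
\tn{f_\ell}_\lambda^2\le CN^{1/2}(\ell/N)^{1/4}.
\]
Write $\ell=2^j\ell_0$ with $1\le\ell_0<2$. We have $\|\xi_0-\Phi_{\ell_0}\|_{-1,\lambda}\le C$. Summing over dyadic scales, we get $\tn{\xi_0-\Phi_\ell}^2_\lambda\le CN^{1/2}(\ell/N)^{1/4}$. By \eqref{var}, this is (B) with $\gamma=1/4$.

\subsection{Proof of Theorem \ref{main}, part (4)}
By Proposition \ref{reduce}, only the value of $v$ remains. By Proposition \ref{known}(3),
\[
v=\lim_{\ve\downarrow0}2\int_0^1(1-t)\,\ell_t^{-1}\big(f_{\rm KPZ}*\varphi_{\ve/\ell_t}*\varphi_{\ve/\ell_t}\big)(0)\,dt .
\]
As $f_{\rm KPZ}$ is continuous and integrable, the convolution is uniformly bounded and tends to $f_{\rm KPZ}(0)$. Finally, $2\int_0^1(1-t)t^{-2/3}dt=9/2$. \qed

\appendix
\section{Useful computations}

We prove Proposition \ref{tasep}. By a time change, we may take $m=1$. The height function is defined by $h(0)=0$ and $h(x+1)-h(x)=\xi_x$. Under TASEP, each local maximum drops by $2$ at rate one. Let $w=w_t$ be the height function at time $t$ started from $-|x|$, independent of $h$.

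We use two known facts. The first is skew time reversibility \cite[Section 2]{MQR}: for fixed $h$ and $y$,
\begin{equation}\label{skew}
h_t(y)\overset{d}{=}\max_x\big(h(x)+w(x-y)\big).
\end{equation}
The second is the one-point estimate, which follows from \cite{LR} through the last passage representation: for $t\ge1$ and $|x|\le3t/4$,
\begin{equation}\label{one}
\PP\big(|w(x)+t/2+x^2/(2t)|>u\,t^{1/3}\big)\le Ce^{-cu}.
\end{equation}

Summation by parts gives $f_\ell=\sum c(y)h(y)$, where $|c(y)|\le C_A\ell^{-2}(1+|y|/\ell)^{-A}$ for every $A$. The transform $\hat c$ vanishes near $0$ and near $\pi$. So $c$ annihilates polynomials on each of $2\ZZ$ and $2\ZZ+1$.

Put $L=\lceil t^{2/3}\rceil$ and $X=h+w$. We write $\cO(b)$ for a random variable whose $L^q$ norm is at most $C_qb$, for every $q$.

\subsection{Two lemmas on random walks}

\begin{lemma}\label{gibbs}
Condition on $w$ outside one or two disjoint open intervals. On each interval, read $w$ from a chosen endpoint, and consider a decreasing event for this path. The conditional probability of these events is at most $4$ times their probability for independent walks with i.i.d.\ steps $\pm1$. Here the mean step of each walk is the slope of $w$ across its interval.
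\end{lemma}

\begin{proof}
Each possible value of $w$ has one more local maximum than it has local minima. Let $q_t(w)=e^t\PP(w_t=w)$. The forward equation then reads $\partial_tq(w)=\sum(q(w')-q(w))$, where $w'$ runs over the paths obtained by raising a local minimum of $w$. So $q_t(w)$ is the probability that the upward dynamics from $w$ has reached $-|x|$ by time $t$. By monotone coupling, it is increasing in $w$.

The conditional law therefore has an increasing density with respect to independent uniform bridges. By the FKG inequality, a decreasing event is at least as likely for the bridges.

A bridge is a walk with the stated mean, conditioned to end at its expected position. The conditional probability of a decreasing event is decreasing in the endpoint. A binomial law with integer mean has that mean as a median. So passing from a bridge to the walk costs a factor of at most $2$.
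\end{proof}

\begin{lemma}\label{cone}
Let $S_0,S_1,S_2$ be independent walks from $0$ with i.i.d.\ steps $\pm1$. Let the mean step be $0$ for $S_0$, and $\beta/\sqrt n$ for $S_1,S_2$. For $d\ge1$, the probability that $S_0+S_1\le d$ and $S_0+S_2\le d$ up to time $n$ is at most
\[
C\Big(\frac{d(1+|\beta|)}{\sqrt n}\Big)^{3/2}\exp\Big(-c\big(\beta-C-2d/\sqrt n\big)_+^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\rho=c_0\sqrt n/(1+|\beta|)$ with $c_0$ small. If $\rho\le Cd$, Hoeffding's inequality at time $n$ suffices. Assume the contrary.

At zero drift, the two sums have correlation $1/2$. A linear map turns them into a planar walk $\zeta_i$ with bounded steps, drift $O(c_0/\rho)$ and covariance $I+O(c_0^2/\rho^2)$. It turns the allowed quadrant into a wedge of angle $2\pi/3$. Let $\tau$ be the exit time. Place the origin so that, up to and including time $\tau$, the walk stays in $\{|\arg\zeta|\le\pi/3,\ |\zeta|\ge C_1\}$, with $C_1$ large and $|\zeta_0|\le Cd$.

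For a small $\ve>0$, let
\[
U(\zeta)=\operatorname{Re}\zeta^{3/2}+|\zeta|\cos(\tfrac54\arg\zeta)+\ve\rho^{-1/2}\big((\operatorname{Im}\zeta)^2-2(\operatorname{Re}\zeta)^2\big).
\]
The quadratic term is positive near the two boundary rays, and the first term dominates it elsewhere. So $U\ge c\rho^{-1/2}|\zeta|^2$ in the wedge for $|\zeta|\le2\rho$. Also $\Delta U\le-c|\zeta|^{-1}-2\ve\rho^{-1/2}$.

In Taylor's formula for one step, the third order terms are $O(|\zeta|^{-3/2})$, and the drift and covariance errors are $O(c_0\rho^{-1/2})$. For $C_1$ large and $c_0$ small, the mean increment of $U$ is thus at most $-\frac\ve2\rho^{-1/2}$. Let $\sigma$ be the first time that $|\zeta_i|\ge\rho$ or $i\ge\rho^2$. Optional stopping gives
\[
c\rho^{3/2}\,\PP(\sigma<\tau)\le U(\zeta_0)\le Cd^{3/2}.
\]
On $\{\sigma<\tau\}$ we have $\sigma\le n/2$ and $(S_0+S_1)(\sigma)\ge-C\sqrt n$. The strong Markov property and Hoeffding's inequality on $[\sigma,n]$ give the exponential factor.
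\end{proof}

\subsection{Proof of \eqref{grad}}
Let $\pi_{x,r}(h)$ be the conditional probability, given $h$, that $\max_{[x,x+r]}X\ge\max_\ZZ X-2$.

\begin{lemma}\label{argmax}
For large $t$, $1\le r\le L/4$, and every $A$,
\[
\E\,\pi_{x,r}^2\le C_A(r/L)^{3/2}(1+|x|/L)^{-A}.
\]
Moreover, $\max_\ZZ X+t/2=\cO(\sqrt L)$.
\end{lemma}

\begin{proof}
Suppose first that $|x|>t/2$. By \eqref{one}, the bound $w(x)\le-|x|$, and Hoeffding's inequality for $h$, we have $X(x)\le X(0)-c|x|$ except with probability $Ce^{-c|x|^{2/3}}$. This suffices.

Let $|x|\le t/2$ and $j=xL^{1/2}/t$, so that $j$ is comparable to $x/L$. For $y,y'\in[x,x+r]$, apply Lemma \ref{gibbs} on the interval of length $L$ which starts at $y$ and contains $y'$. With \eqref{one} and Hoeffding's inequality, this shows that the negative part of $w(y')-w(y)+(y'-y)x/t$ is $\cO(|y'-y|^{1/2})$. Exchanging $y$ and $y'$ gives the same bound for the positive part. By Kolmogorov's chaining argument,
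\begin{equation}\label{osc}
d:=2+\osc_{[x,x+r]}X\le|j|\,r/\sqrt L+\cO(\sqrt r).
\end{equation}

Condition on $w$ outside $(x-L,x)$ and $(x+r,x+r+L)$. Let $\beta_\mp/\sqrt L$ be the slopes of $w$ across these intervals, read away from $[x,x+r]$. By \eqref{one}, $\beta_\pm=\mp j+\cO(1)$. The event defining $\pi_{x,r}$ forces $X$ to rise by at most $d$ along each interval.

By Lemma \ref{gibbs}, $\pi_{x,r}$ is at most $4$ times the average over $w$ of a product $q_+q_-$. Here $q_\pm$ is the corresponding probability, given $h$, for an i.i.d.\ walk in place of $w$. Given $w$ and the increments of $h$ on $[x,x+r]$, the variables $q_+$ and $q_-$ are independent. Their second moments are the probabilities in Lemma \ref{cone}. By Jensen's inequality,
\[
\E\,\pi_{x,r}^2\le C\,\E\Big[\frac{d^3}{L^{3/2}}(1+|\beta_+|+|\beta_-|)^3\,e^{-c(\max(\beta_+,\beta_-)-C-2d/\sqrt L)_+^2}\Big].
\]
By \eqref{osc}, $d=\cO((1+|j|)\sqrt r)$ and $\max(\beta_+,\beta_-)-2d/\sqrt L\ge|j|/2-\cO(1)$. H\"older's inequality gives the first claim.

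For the second, cut $\ZZ$ into intervals of length $\lfloor L/4\rfloor$. On the $i$-th one, $\max X+t/2=\cO((1+i^2)\sqrt L)$. This follows from \eqref{one} and \eqref{osc} within distance $t/2$ of the origin, and from the Lipschitz property beyond. The global maximum lies in this interval with probability at most $C_A(1+|i|)^{-A}$. Apply Schwarz's inequality and sum over $i$.
\end{proof}

Let $\mathsf H_t$ be the expected value of $h_t(0)$, as a function of the initial height. An exchange at $x,x+r$ moves the height by $2$ on $(x,x+r]$, or not at all. So \eqref{skew} gives $|\nabla_{x,x+r}\mathsf H_t|\le2\pi_{x,r}$. By Lemma \ref{argmax}, $\cE_r(\mathsf H_t)\le Cr^{3/2}L^{-1/2}$ for large $t$ and $r\le L/4$.

In the remaining cases the same bound follows from $\cE_r(\mathsf H_t)\le2r$, which is \eqref{energy} for $\phi=\mathbf 1_{x<0}$. Finally, $P_t^0f_\ell$ is a combination of translates of $\mathsf H_t$, with coefficients satisfying $\sum|c(y)|\le C/\ell$. This proves \eqref{grad}. \qed

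\subsection{Proof of \eqref{smooth}}
Now $t=(K\ell)^{3/2}$, so $L=\lceil K\ell\rceil$. We may assume that $K$ is large. Put $M=K^{1/80}$ and $W=\lceil ML\rceil$. Let $\mathcal G$ be the event that $|h|\le M\sqrt L$ on $[-W,W]$. Its complement has probability at most $Ce^{-cM}$. Let $\tilde h$ be the lowest height function which agrees with $h$ on $[-W,W]$.

\emph{Step 1: truncation.} We have
\[
P_t^0f_\ell=\sum_yc(y)\,\E[h_t(y)+t/2\mid h].
\]
By Lemma \ref{argmax}, the conditional expectations are $\cO(\sqrt{L+|y|})$. So we may discard the terms with $|y|>\sqrt K\ell$.

Starting from $\tilde h$ restricts the maximum in \eqref{skew} to $[-W,W]$. By Lemma \ref{argmax} and H\"older's inequality, in the remaining terms we may restrict to $\mathcal G$, replace $h$ by $\tilde h$, and clip $\tilde h_t(y)+t/2$ at the levels $\pm M\sqrt L+O(1)$. All these changes cost $O(\ell^{-1/2}K^{-A})$ in $L^2$, for every $A$.

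For $y$ of a fixed parity, the clipped expectation is a constant minus twice a sum of $O(M\sqrt L)$ functions
\[
\Psi(y)=\PP(\tilde h_t(y)\le a\mid h),\qquad a=-t/2+O(M\sqrt L),\quad a\equiv y\bmod2 .
\]
We claim that, on $\mathcal G$, each $\Psi$ extends analytically to the complex disc $|y|\le L$, with
\begin{equation}\label{entire}
|\Psi(y)|\le\exp(CM^9).
\end{equation}

\emph{Step 2: conclusion from \eqref{entire}.} The Taylor polynomial $\Pi$ of $\Psi$ of degree $\lceil M^{10}\rceil$ is within $e^{-M}$ of $\Psi$ on $[-L/2,L/2]$. It is bounded by $2$ at the integers of the right parity there. Its squared degree is $O(K^{1/4})$, which is small compared to $L$. Markov's inequality for polynomials then gives $|\Pi|\le4$ on the whole interval, and $|\Pi^{(i)}|\le C_i(K^{1/4}/L)^i$.

So, on $|y|\le\sqrt K\ell$, the function $\Psi$ is within $C_iK^{-i/4}$ of a polynomial of degree less than $i$. This polynomial is bounded everywhere by $C_i(1+|y|/(\sqrt K\ell))^i$. Since $c$ annihilates it and decays rapidly, $\sum_{|y|\le\sqrt K\ell}c(y)\Psi(y)=O(\ell^{-1}K^{-i/4})$ for each parity. As $i$ is arbitrary, \eqref{smooth} follows.

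\emph{Step 3: proof of \eqref{entire}.} Let $x_1>x_2>\cdots$ be the particles of $\tilde h$. Let $J$ of them lie in $[-W,W)$, and $J_+$ in $[0,W)$. On $\mathcal G$, we have $x_i+2i=W+O(M\sqrt L)$ for $i\le J+1$. The event $\tilde h_t(y)\le a$ says that particle $n=J_+-(a+y)/2$ is at a site $\ge y$ at time $t$. Here
\[
n=t/4+n',\qquad n'=(W-y)/2+\beta,
\]
where $\beta=O(M\sqrt L)$ does not depend on $y$.

Let $\mathsf B$ be the walk which steps by $-i$ with probability $2^{-i}$, $i\ge1$. Let $\tau=\min\{i\ge0:\mathsf B_i>x_{i+1}\}$. By \cite[Theorem 2.6]{MQR}, $\Psi(y)=\det(I-\mathsf K)$ on $\ell^2(\{\zeta<y\})$, where
\begin{multline*}
\mathsf K(\zeta,\zeta')=\sum_{x\in\ZZ}\oint\frac{du}{2\pi iu}(2u)^{x-\zeta}\Big(\frac{1-u}u\Big)^ne^{t(u-1/2)}\\
\times\E_{\mathsf B_0=x}\Big[\mathbf 1_{\tau<n}\oint\frac{du'}{2\pi i(1-u')}(2-2u')^{\zeta'-\mathsf B_\tau}\Big(\frac{1-u'}{u'}\Big)^{n-\tau}e^{t(u'-1/2)}\Big],
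\end{multline*}
and the contours enclose $0$ but not $1$. All sites to the left of $-W$ are occupied, so $\tau\le J$ or $\tau=\infty$. Since $J<n$, we may replace $\{\tau<n\}$ by $\{\tau\le J\}$.

Substitute $\zeta=y-1-l$ and $\zeta'=y-1-l'$, with $l,l'\ge0$. Put
\[
e_u(l)=(2u)^l,\quad e'_{u'}(l')=(2-2u')^{-l'},\quad\chi(u)=4u(1-u),\quad\Xi(u)=\Big(\frac{1-u}u\Big)^{t/4}e^{t(u-1/2)}.
\]
Then $\mathsf K$ is the integral of $e_u\otimes e'_{u'}$ against $du\,du'/((2\pi i)^2u(1-u'))$, with weight
\begin{equation}\label{weight}
\Xi(u)\Xi(u')\chi(u)^{n'}\sum_x(2u)^{x-W+1-2\beta}\,\E_x\big[\chi(u')^{\tau-n'}(2-2u')^{W-1+2\beta-\mathsf B_\tau-2\tau};\,\tau\le J\big].
\end{equation}
Powers are defined by the principal logarithms of $u$ and $1-u$. The variable $y$ enters only through $n'$, so this formula is analytic in $y$.

Take the contours $u=\frac12(1-\sigma)e^{i\theta}$ and $u'=\frac12(1-\sigma)e^{i\theta'}$, with $|\theta|,|\theta'|\le\pi$ and $\sigma=C_0M/\sqrt L$. At $\theta=0$ we have $\log|\Xi|\le Ct\sigma^3$. The derivative of $\log|\Xi|$ with respect to $\cos\theta$ is $t|u|(1-|2-2u|^{-2})\ge ct\sigma$. Hence
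\[
\log|\Xi(u)|\le Ct\sigma^3-ct\sigma\theta^2,\qquad|\log\chi(u)|\le C(\sigma^2+\theta^2),\qquad0\le\log|2-2u|\le\sigma+C\theta^2 .
\]
The exponents of $\chi$ in \eqref{weight} are $O(ML)$. On $\{\tau\le J\}$ we have $\mathsf B_\tau+2\tau\ge W-CM\sqrt L$, so the exponent of $2-2u'$ is at most $CM\sqrt L$. Doob's inequality for $e^{2\sigma(\mathsf B_i+2i)}$ gives
\[
\PP_x(\tau\le J)\le\min\big(1,\ e^{CM^3-2\sigma(W-x)}\big).
\]
If $C_0$ is large, the weight \eqref{weight} is therefore bounded by
\[
\sigma^{-1}\exp\big(CM^3-cML(\theta^2+\theta'^2)\big)
\]
for all complex $|y|\le L$. Also $\|e_u\|_{\ell^2},\|e'_{u'}\|_{\ell^2}\le C\sigma^{-1/2}$.

Fix an integer $i\ge1$. Discard the part $|\theta|>i\sigma$, and cut the rest of the $u$-contour into $O(i)$ arcs of length at most $\sigma/20$. The vector $e_u$ is analytic, with norm $O(\sigma^{-1/2})$, within distance $\sigma/4$ of the contour. On each arc, replace it by its Taylor polynomial of degree $i$. This gives an operator of rank $O(i^2)$ within $e^{CM^3}2^{-i}$ of $\mathsf K$ in norm.

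So the singular values of $\mathsf K$ satisfy $s_l\le\exp(CM^3-c\sqrt l)$. Finally,
\[
\log|\det(I-\mathsf K)|\le\sum_l\log(1+s_l)\le CM^9,
\]
which is \eqref{entire}. \qed

\end{document}
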